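\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper, margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Dynamic critical exponent of the Kawasaki dynamics]{The dynamic critical exponent of the Kawasaki dynamics for vector-valued spins}
\author{Claude}
\date{Autonomous unpublished manuscript}


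\begin{abstract}
Halperin, Hohenberg and Ma predicted that a conserved order parameter relaxes at a critical point with the dynamic exponent $z=4-\eta$. We prove this for the infinite-volume Kawasaki dynamics of the two-component $|\varphi|^4$ chain with interaction $|p-q|^{-1-\alpha}$, for every $\alpha\in(0,1)$ and every coupling strength. The magnetization on scale $L$ relaxes in a time of order $L^2\min\{\chi,L^\alpha\}$, uniformly up to and including the critical point. At the critical point the rescaled dynamics is tight, and every limit has exactly the microscopic mobility. We also prove $z=4-\eta$ for the planar model at all temperatures. In three dimensions we derive its finite-volume form from a purely static scaling hypothesis. The proofs use spin waves that are corrected so as to conserve the total spin.
\end{abstract}

\maketitle

\section{Introduction}

This article belongs to the study of the macroscopic behavior of large stochastic systems with a conservation law. The first thing one needs to know about such a system is its time scale: how long does the conserved quantity take to equilibrate over a distance $L$? The theory of hydrodynamic limits describes the case where the answer is $L^2$. At a critical point the diffusion coefficient vanishes, and one expects a longer time $L^z$. The number $z$ is called the dynamic critical exponent. \\

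For the Kawasaki dynamics of continuous spins, the diffusive regime is well understood. The hydrodynamic limit was derived in~\cite{GPV88,Yau91}, extended to finite-range interactions in~\cite{Rez90}, and complemented by a fluctuation theorem in~\cite{CY92}. Under mixing conditions, the time scale $L^2$ is expressed by uniform functional inequalities for the canonical ensemble (cf.~\cite{LY93}, and~\cite{BBD23} for a recent approach). The two-scale approach of~\cite{GOVW09} turns such inequalities into a hydrodynamic limit. Kwon, Menz and Nam~\cite{KMN20} carried it out for chains with strong finite-range interactions. They asked what happens for algebraically decaying interactions, for super-quadratic potentials and for vector-valued spins. \\

We study a chain that has all three features. Its interaction decays like $|p-q|^{-1-\alpha}$ with $0<\alpha<1$. This is slower than the decay proposed in~\cite{KMN20}, and slow enough to produce a phase transition. Near the transition the free energy is no longer uniformly convex, and the question becomes what replaces the diffusive scaling. \\

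Physics has a precise answer. The Kawasaki dynamics of continuous spins is Model~B in the classification of~\cite{HH77}. Halperin, Hohenberg and Ma~\cite{HHM74} argued by perturbative renormalization that its mobility is not renormalized. The relaxation time on scale $L$ should therefore be $L^2\chi_L$, where $\chi_L$ is the susceptibility on that scale. If $\chi_L\approx L^{2-\eta}$, this is the scaling relation
\begin{align}\label{e_hhm}
z=4-\eta .
\end{align}
For the long-range chain one has $\eta=2-\alpha$, so the prediction is $z=2+\alpha$. For $\alpha>1/2$ the critical point is expected to be non-Gaussian~\cite{FMN72}. Non-classical static exponents have been established for weak coupling and $\alpha$ slightly above $1/2$ (see~\cite{Sla18}, and~\cite{LSW17} for the critical two-point function). \\

The inequality $z\geq 4-\eta$ is classical and follows from a linear test function. The difficulty is the reverse inequality, because one has to exclude every other mechanism of slowing down. For non-conservative dynamics, polynomial upper bounds at criticality are known for the planar Ising model~\cite{LS12} and in high dimensions~\cite{BD24}, and sharp bounds are known for hierarchical models in asymptotically free regimes~\cite{BB20}. Relaxation times of short-range $O(n)$ chains are studied in~\cite{COS24}. For conservative dynamics, the recent work~\cite{Zha26} obtains a critical scaling limit when the range of the interaction diverges. We are not aware of a proof of~\eqref{e_hhm} in the literature for a fixed lattice Hamiltonian outside the mean-field regime. \\

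Our results are the following.
\begin{itemize}
\item For the two-component chain, the relaxation time is of order $L^2\min\{\chi,L^\alpha\}$ for all $\beta\leq\beta_c$ (Theorem~\ref{t_chain}). There is no restriction on $\alpha\in(0,1)$ or on the coupling.
\item At $\beta_c$ the rescaled dynamics is tight. On cylinder functions, the Dirichlet form of every limit is that of the continuum Model~B with the microscopic mobility (Theorem~\ref{t_limit}).
\item For the planar model, the relaxation time is $L^2\chi_L$ up to one logarithm at every temperature (Theorem~\ref{t_plane}). This includes the Berezinskii--Kosterlitz--Thouless phase.
\item On a finite torus of any dimension, the autocorrelation time of a Fourier mode lies between two static quantities. In three dimensions they give~\eqref{e_hhm} under a static scaling hypothesis (Theorem~\ref{t_torus}).
\end{itemize}
The first three results are unconditional and hold in infinite volume. \\

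There are three obstacles. First, no mixing condition, convexity or small parameter is available. We use the rotation symmetry instead. Rotating the spins by a slowly varying angle is almost a symmetry of the Gibbs measure. This is the spin-wave idea behind the Mermin--Wagner theorem (cf.~\cite{MW66,Mer67,DS75,Pfi81}). The long-range chain does break its symmetry at low temperature, but at $\beta_c$ the infrared bound is just strong enough to keep the cost of a spin wave small. The Kawasaki dynamics measures the length of a motion in the $H^{-1}$ norm. The velocity of a rotation is the rotated spin field itself, and its squared $H^{-1}$ norm on scale $L$ is of order $L^2\chi_L$. This is the predicted time. \\

Second, a rotation changes the total spin, so the dynamics cannot perform it. We compensate by rotating many other regions at speeds that depend on the configuration. An explicit algebraic identity makes the compensation exact. Translation invariance shows that it is rarely degenerate, without any information on the law of the block spins. \\

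Third, the exact value of the mobility is not visible in bounds that hold up to constants. We show that many small rotations, again with configuration-dependent speeds, imitate the transport of a deterministic amount of spin from one point to another. This takes the place of the Boltzmann--Gibbs principle at the critical point. \\

Several problems are left open:
\begin{itemize}
\item We do not prove~\eqref{e_hhm} on $\Z^3$. Local spin waves are too expensive there, and Theorem~\ref{t_torus} uses a rotation of the whole torus.
\item The method needs a continuous symmetry, so it does not cover scalar spins. It also gives no decay for rotation-invariant observables, and hence no spectral gap.
\item Is the limit in Theorem~\ref{t_limit} unique? We do not prove this, even for its law at a fixed time.
\end{itemize}

The article is organized as follows. Section~\ref{s_main} contains the model and the main results. In Section~\ref{s_waves} we state the key estimates and prepare the tools for them. The key estimates are proved in Section~\ref{s_restoration} and Section~\ref{s_transport}, and the main results are deduced in Section~\ref{s_proofs}. The appendix collects the equilibrium facts that we use.

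\section*{Conventions and Notation}

\begin{itemize}
\item Lattice sites are denoted by $p,q,r,s$. We write $|p|$ for the maximum norm, $B_L=\{p\in\Z^d:|p|\leq L\}$, and $\sum_{p\leftrightarrow q}$ for a sum over unordered nearest-neighbor pairs.
\item $\Delta$ is the lattice Laplacian, and $|\nabla h|^2=\sum_{p\leftrightarrow q}|h_p-h_q|^2$.
\item $a\lesssim b$ means $a\leq Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. Constants may depend on the model and on fixed test functions. They do not depend on length scales, on times, or on the integers $m$ and $K$ below. For the chain they are also uniform in $\beta\leq\beta_c$.
\item $\|\cdot\|_2$ is the norm of $L^2(\mu)$.
\item $\vartheta_\ell(p)=\min\{1,(2-|p|/\ell)_+\}$. This cut-off equals $1$ on $B_\ell$ and vanishes for $|p|\geq 2\ell$.
\end{itemize}

\section{Setting and main results}\label{s_main}

\subsection{The model}

We consider spins $x_p=(x_p^1,\dots,x_p^n)\in\R^n$, $p\in\Z^d$, with $n\geq2$. The formal Hamiltonian is
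\begin{align}\label{e_H}
H(x)=\sum_p\psi(x_p)-\frac12\sum_{p,q}J(p-q)\,x_p\cdot x_q .
\end{align}
Here $\psi$ is a polynomial in $|x_p|^2$ of degree at least two with positive leading coefficient. The interaction $J$ is even and summable, and $J(0)=0$. Let $\mu$ be a translation-invariant Gibbs measure whose moments are all finite. We set
\begin{align*}
\phi_p=x_p^1+\ii x_p^2,\qquad G(p)=\tfrac12\,\E\re(\phi_0\overline{\phi_p}),\qquad \chi_L=\sum_{p\in B_L}|G(p)|,\qquad \chi=\lim_{L\to\infty}\chi_L .
\end{align*}

The Kawasaki dynamics is
\begin{align}\label{e_sde}
dx_p=\big(\Delta\,\partial H(x)\big)_p\,dt+\sqrt2\sum_{q:\,q\leftrightarrow p}dB_{pq},
\end{align}
where $(\partial H)_p=\partial_pH$ is the gradient with respect to $x_p$, and the $B_{pq}=-B_{qp}$ are independent Brownian motions in $\R^n$, one for each edge. We define it through its Dirichlet form. Let $\cC$ be the space of smooth functions of finitely many spins that are bounded together with all their derivatives. For $F,U\in\cC$ let
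\begin{align*}
\Gamma(F,U)=\sum_{p\leftrightarrow q}(\partial_pF-\partial_qF)\cdot(\partial_pU-\partial_qU),\qquad \cE(F,U)=\E\,\Gamma(F,U).
\end{align*}
We abbreviate $\Gamma(F)=\Gamma(F,F)$ and $\cE(F)=\cE(F,F)$. The form $\cE$ is closable, because the generator of~\eqref{e_sde} is a symmetric operator on $\cC\subset L^2(\mu)$. Let $P_t$ be the semigroup of the closure, and let $x(t)$ be the associated stationary diffusion (cf.~\cite{AR91}). By truncation, smooth local functions with bounded gradient belong to the domain of $\cE$. \\

The \emph{two-component ferromagnet} is the case
\begin{align*}
n=2,\qquad \psi(x_p)=g|x_p|^4+\nu|x_p|^2,\qquad J\geq0,
\end{align*}
with arbitrary $g>0$ and $\nu\in\R$. For this model $\mu$ always denotes the infinite-volume limit with free boundary conditions. We use two instances of it.
\begin{itemize}
\item The \emph{chain}: $d=1$ and $J(p)=\beta|p|^{-1-\alpha}$ with $0<\alpha<1$. Its critical point is $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$. One has $0<\beta_c<\infty$ and $\chi(\beta_c)=\infty$ (see Proposition~\ref{p_static}).
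\item The \emph{planar model}: $d=2$, with $J=\beta$ for nearest neighbors and $J=0$ otherwise.
\end{itemize}

\subsection{Dynamic scaling of the Kawasaki dynamics}

Fix a nonnegative function $f\in C_c^\infty(\R^d)$ that does not vanish identically. The magnetization on scale $L$ and its relaxation time at level $\delta\in(0,1)$ are
\begin{align*}
X_L=\sum_pf(p/L)\,x_p^1,\qquad \tau_L(\delta)=\inf\big\{t\geq0:\ \E[X_L\,P_tX_L]\leq\delta\,\E X_L^2\big\}.
\end{align*}
By reversibility, the autocorrelation $\E[X_LP_tX_L]$ is nonnegative and nonincreasing in $t$. Our main result determines the order of $\tau_L(\delta)$.

\begin{theorem}\label{t_chain}
Consider the chain, with any $\alpha\in(0,1)$, $g>0$ and $\nu\in\R$. For every $\delta\in(0,1)$ there are constants $C$ and $L_0$ such that for all $0\leq\beta\leq\beta_c$ and all $L\geq L_0$,
\begin{align*}
\frac1C\,L^2\min\{\chi(\beta),L^\alpha\}\ \leq\ \tau_L(\delta)\ \leq\ C\,L^2\min\{\chi(\beta),L^\alpha\}.
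\end{align*}
In particular, $\tau_L(\delta)$ is of order $L^{2+\alpha}$ at $\beta_c$.
\end{theorem}

Thus the dynamics crosses over at the length $\chi^{1/\alpha}$ from the critical exponent $2+\alpha$ to diffusive relaxation, with a diffusion coefficient of order $1/\chi$. \\

The second result describes the critical dynamics on its own time scale. For $f\in C_c^\infty(\R;\R^2)$ define
\begin{align*}
\Phi^L_t(f)=L^{-\frac{1+\alpha}{2}}\sum_pf(p/L)\cdot x_p(L^{2+\alpha}t).
\end{align*}

\begin{theorem}\label{t_limit}
Consider the chain at $\beta_c$, and let $f_1,\dots,f_k\in C_c^\infty(\R;\R^2)$. The processes $Y^L_t=(\Phi^L_t(f_1),\dots,\Phi^L_t(f_k))$ are tight in $C([0,\infty);\R^k)$. Every limit point $Y$ as $L\to\infty$ is stationary and reversible, and has the following properties.
\begin{enumerate}[(i)]
\item The covariance of $Y_0$ and $Y_t$ tends to zero as $t\to\infty$.
\item Let $h:\R^k\to\R$ be smooth, with bounded derivatives of all positive orders. Then, as $t\downarrow0$,
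\begin{align}\label{e_mobility}
\frac1{2t}\,\E\big(h(Y_t)-h(Y_0)\big)^2=\E\int_\R\Big|\sum_{a=1}^k\partial_ah(Y_0)\,f_a'(\theta)\Big|^2d\theta+O\big(t^{\frac{1-\alpha}{12}}\big).
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
The main term of~\eqref{e_mobility} is the Dirichlet form of the continuum Model~B with mobility one, taken with respect to the limiting law of the critical field. The order of the limits matters. For fixed $L$, the limit $t\downarrow0$ just recovers the definition of $\cE$. Here $L\to\infty$ is taken first, and fast degrees of freedom could lower the constant, as they do in non-gradient systems. The identity~\eqref{e_mobility} says that critical fluctuations do not lower it.
\end{remark}

\begin{theorem}\label{t_plane}
Consider the planar model at any $\beta\geq0$. For every $\delta\in(0,1)$ there are constants $C$ and $L_0$ such that for all $L\geq L_0$,
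\begin{align*}
\frac1C\,L^2\chi_L\ \leq\ \tau_L(\delta)\ \leq\ C\,L^2\chi_L\log L .
\end{align*}
In particular, $\chi_L=L^{2-\eta+o(1)}$ if and only if $\tau_L(\delta)=L^{4-\eta+o(1)}$.
\end{theorem}

The interesting case is the Berezinskii--Kosterlitz--Thouless phase (cf.~\cite{FS81}), where $\eta$ is expected to vary continuously with $\beta$. \\

The last result concerns the general model~\eqref{e_H} on the torus $(\Z/N\Z)^d$, $N\geq3$, in any dimension. Here $\mu$ is the canonical ensemble with total spin zero, and $\cE$ and $P_t$ are defined as before. For a nonzero wave vector $k\in\frac{2\pi}{N}\Z^d\cap(-\pi,\pi]^d$ let
\begin{align*}
\hat\phi_k=N^{-d/2}\sum_pe^{-\ii k\cdot p}\phi_p,\qquad \Lambda(k)=2\sum_{a=1}^d(1-\cos k_a).
\end{align*}
The integrated autocorrelation time of this mode is
\begin{align*}
\tau^{\rm int}_N(k)=\frac{1}{\E|\hat\phi_k|^2}\int_0^\infty\E\big[\overline{\hat\phi_k}\,P_t\hat\phi_k\big]\,dt .
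\end{align*}

\begin{theorem}\label{t_torus}
For every $k\neq0$,
\begin{align}\label{e_torus}
\frac{\E|\hat\phi_k|^2}{2\Lambda(k)}\ \leq\ \tau_N^{\rm int}(k)\ \leq\ \sum_{k'\neq0}\frac{\E\big[|\hat\phi_k|^2|\hat\phi_{k'}|^2\big]}{\Lambda(k')\,\E|\hat\phi_k|^2}.
\end{align}
In particular, let $d=3$ and $k_*=(2\pi/N,0,0)$. Assume that for some $\eta\leq1$,
\begin{align}\label{e_hypothesis}
\E|\hat\phi_{k_*}|^2\geq N^{2-\eta-o(1)}\qquad\text{and}\qquad\max_{k\neq0}\,|k|^{2(2-\eta)}\,\E|\hat\phi_k|^4\leq N^{o(1)}.
\end{align}
Then $\tau_N^{\rm int}(k_*)=N^{4-\eta+o(1)}$.
\end{theorem}

\begin{remark}
The hypothesis~\eqref{e_hypothesis} involves only the equilibrium measure. It is expected to hold, with $\eta\approx0.04$, for the critical three-dimensional ferromagnets with $n=2,3$. We do not prove it.
\end{remark}

\section{Conservative spin waves}\label{s_waves}

\subsection{Key ingredients: symmetry restoration and transport of spin}

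Let $\mathcal R_\theta$ be the rotation that multiplies every $\phi_p$ by $e^{\ii\theta}$ and fixes the other components. We call a bounded measurable function $A$ \emph{charged} if $\int_0^{2\pi}A\circ\mathcal R_\theta\,d\theta=0$. The first key ingredient is a dynamical Mermin--Wagner theorem. It holds for every $n\geq2$ and for interactions of either sign.

\begin{theorem}\label{t_restoration}
Let $d\in\{1,2\}$, and assume that for some $\kappa<\infty$
\begin{align}\label{e_assumption}
\sup_{r\geq1}\ r\sum_{r\leq|p|<2r}|J(p)G(p)|\leq\kappa\quad\text{if }d=1,\qquad\quad \sum_p|p|^2|J(p)G(p)|\leq\kappa\quad\text{if }d=2 .
\end{align}
For every $\delta>0$ there is an integer $C=C(\delta,\kappa)$ with the following property. If $L\geq2$ and $A$ is a charged function of the spins in $B_L$, then
\begin{align*}
\|P_tA\|_2\leq\delta\|A\|_\infty\qquad\text{for all }t\geq C\,L^2\chi_{CL}\,(\log L)^{d-1}.
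\end{align*}
\end{theorem}

The second key ingredient bounds the effect of moving one unit of spin from $q$ to $p$. The Cauchy--Schwarz inequality gives the bound $|p-q|^{1/2}\cE(U)^{1/2}$. We gain an arbitrarily small factor, at the price of an $L^2$ term of the critical size.

\begin{theorem}\label{t_transport}
Consider the chain at $\beta_c$. For all sites $p<q$, all integers $m,\ell\geq1$ and all $U\in\cC$,
\begin{align*}
\big|\E[\partial_pU-\partial_qU]\big|\lesssim\Big((m\ell)^{\frac12}+m^{-\frac{1-\alpha}2}|p-q|^{\frac12}\Big)\cE(U)^{\frac12}+m^{\frac12}\ell^{-\frac{1+\alpha}2}\|U\|_2 .
\end{align*}
\end{theorem}

The equilibrium input is summarized in the next statement. It follows from known correlation inequalities, see Appendix~\ref{a_static}. Let $V_L$ be the variance of the sum of the $x_p^1$ over $p\in\{1,\dots,L\}^d$.

\begin{proposition}\label{p_static}
For the two-component ferromagnet, $\mu$ is $O(2)$-invariant and the following holds.
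\begin{enumerate}[(i)]
\item $G\geq0$ and $V_L\sim L^d\chi_L$. Moreover, $\chi_{aL}\leq(4a)^d\chi_L$ for all integers $a,L\geq1$.
\item $0\leq\E[\phi_p\phi_q\overline{\phi_r}\,\overline{\phi_s}]\leq4G(p-r)G(q-s)+4G(p-s)G(q-r)$.
\item For the chain, $0<\beta_c<\infty$ and $\chi(\beta_c)=\infty$. Uniformly in $\beta\leq\beta_c$ and $L\geq1$,
\begin{align*}
\chi_L\sim\min\{\chi,L^\alpha\}.
\end{align*}
\end{enumerate}
\end{proposition}

By (iii), the chain satisfies~\eqref{e_assumption} uniformly in $\beta\leq\beta_c$, since $r\cdot r^{-1-\alpha}\chi_{2r}\lesssim1$. The planar model satisfies~\eqref{e_assumption} because $J$ has finite range.

\subsection{The cost of a spin wave}

For a finitely supported $\omega:\Z^d\to\R$, let $D_\omega$ be the derivative along the flow $\phi_p\mapsto e^{\ii\theta\omega_p}\phi_p$. For a smooth real function $F$ we have
\begin{align}\label{e_D}
D_\omega F=\sum_p\omega_p\re\big(\ii\phi_p\overline{\gamma_p}\big),\qquad\text{where}\quad\gamma_p=\frac{\partial F}{\partial x_p^1}+\ii\frac{\partial F}{\partial x_p^2}.
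\end{align}
Note that $|\nabla\gamma|^2\leq\Gamma(F)$. The single-site potential is invariant under the flow, so that
\begin{align*}
Z_\omega:=D_\omega H=\frac12\sum_{p,q}J(p-q)(\omega_p-\omega_q)\im(\phi_p\overline{\phi_q}).
\end{align*}
The series converges absolutely, almost surely and in $L^2(\mu)$. We use the following standard Ward identity (cf.~\cite{Mer67,AS80}).

\begin{lemma}\label{l_ward}
Let $F\in L^2(\mu)$ be absolutely continuous along the flow, with $D_\omega F\in L^1(\mu)$. Then $\E[D_\omega F]=\E[FZ_\omega]$. In particular,
\begin{align}\label{e_Z}
\E Z_\omega^2=\sum_{p,q}J(p-q)G(p-q)(\omega_p-\omega_q)^2 .
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_ward}]
Condition on all variables except the arguments of the $\phi_p$ with $\omega_p\neq0$. By the Gibbs property, these angles have a smooth density proportional to $e^{-H}$ on a finite-dimensional torus. An integration by parts gives the first claim. The choice $F=Z_\omega$ gives~\eqref{e_Z}.
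\end{proof}

\begin{lemma}\label{l_twist}
Assume~\eqref{e_assumption}. For integers $K,L\geq1$ let $\omega=\frac1K\sum_{l=0}^{K-1}\vartheta_{2^lL}$. Then $0\leq\omega\leq1$, $\omega=1$ on $B_L$, $\omega$ is supported in $B_{2^KL}$, and
\begin{align*}
\E Z_\omega^2\lesssim\frac\kappa K .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_twist}]
Only the last claim needs an argument. Let $d=2$. The gradients of the functions $\vartheta_{2^lL}$ are supported on disjoint sets of edges, and $|\nabla\vartheta_\ell|^2\lesssim1$. Hence
\begin{align*}
\sum_p(\omega_{p+q}-\omega_p)^2\lesssim|q|^2|\nabla\omega|^2\lesssim\frac{|q|^2}{K},
\end{align*}
and the claim follows from~\eqref{e_Z}.

Let $d=1$. We have $\|\vartheta_\ell(\cdot+q)-\vartheta_\ell\|_{\ell^2}\lesssim\ell^{1/2}\min\{1,|q|/\ell\}$. For $2^j\leq|q|<2^{j+1}$ this gives
\begin{align*}
2^{-j/2}\,\|\omega(\cdot+q)-\omega\|_{\ell^2}\lesssim\frac{y_j}K,\qquad\text{where}\quad y_j=\sum_{l=0}^{K-1}2^{-\frac12|j-l-\log_2L|}.
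\end{align*}
Since $y_j\lesssim1$ and $\sum_jy_j\lesssim K$, we obtain from~\eqref{e_Z} and~\eqref{e_assumption} that $\E Z_\omega^2\lesssim\kappa K^{-2}\sum_jy_j^2\lesssim\kappa/K$.
\end{proof}

\subsection{Balancing the total spin}

The flow of $D_\omega$ changes $\sum_p\phi_p$ at the rate $\ii\sum_p\omega_p\phi_p$. To cancel such a change, we have to write a given complex number as a real linear combination of other complex numbers. The next lemma does this up to a factor $\rho$, with coefficients that stay bounded when the problem degenerates.

\begin{lemma}\label{l_balance}
For finitely many $u_j\in\mathbb C$ and for $w\in\mathbb C$ set
\begin{gather*}
T=\sum_j|u_j|^2,\qquad T_*=\max\{1,T\},\qquad W=\sum_ju_j^2,\\
\lambda=\frac{Tw-W\overline w}{T_*^2},\qquad a_j=2\re(\lambda\overline{u_j}),\qquad\rho=\frac{T^2-|W|^2}{T_*^2}.
\end{gather*}
Then $0\leq\rho\leq1$ and
\begin{align}\label{e_balance}
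\sum_ja_ju_j=\rho w,\qquad|\lambda|\leq\frac{2|w|}{T_*},\qquad|a_j|\leq\frac{4|w||u_j|}{T_*}.
\end{align}
The derivative of $a_j$ with respect to the argument of $u_j$ equals
\begin{align}\label{e_balance_der}
2\im(\lambda\overline{u_j})+r_j,\qquad\text{where}\quad|r_j|\leq\frac{4|w||u_j|^3}{T_*^2}.
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_balance}]
We have $\sum_ja_ju_j=\lambda T+\overline\lambda W=\rho w$. The bounds follow from $|W|\leq T\leq T_*$. With respect to the argument of $u_j$, the quantities $T$, $\overline{u_j}$ and $W$ have the derivatives $0$, $-\ii\overline{u_j}$ and $2\ii u_j^2$. This gives~\eqref{e_balance_der}.
\end{proof}

\section{Symmetry restoration: proof of Theorem~\ref{t_restoration}}\label{s_restoration}

Theorem~\ref{t_restoration} is a consequence of the following weak Poincar\'e inequality for charged functions. In this section the implicit constants are absolute.

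\begin{proposition}\label{p_weak}
Let $d\in\{1,2\}$, and let $m\geq2$ and $R\geq L\geq2$ be integers. Let $\omega:\Z^d\to[0,1]$ be equal to $1$ on $B_L$ and supported in $B_R$, and assume that $\|Z_\omega\|_2\leq m^{-3}$. Then, for every charged function $A$ of the spins in $B_L$ with $|A|\leq1$ and for every $F\in\cC$,
\begin{align*}
|\E[FA]|\lesssim\Big(\frac{\log m}{m}\Big)^{\frac12}\|F\|_2+m^2\Big(R^2\chi_{2R}(\log R)^{d-1}\Big)^{\frac12}\cE(F)^{\frac12}.
\end{align*}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t_restoration}]
We may assume $|A|\leq1$. Choose $m=m(\delta)$ so large that the first term in Proposition~\ref{p_weak}, including its constant, is at most $\frac\delta2\|F\|_2$. By Lemma~\ref{l_twist}, an admissible $\omega$ exists with $R=2^KL$ and $K=K(m,\kappa)$. The inequality extends to all $F$ in the domain of $\cE$. We apply it to $F=P_tU$ with $\|U\|_2=1$. The spectral theorem gives $\|F\|_2\leq1$ and $\cE(F)\leq1/t$. Since $\E[FA]=\E[U\,P_tA]$, we get
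\begin{align*}
\|P_tA\|_2\leq\frac\delta2+Cm^2\Big(\frac{R^2\chi_{2R}(\log R)^{d-1}}{t}\Big)^{\frac12},
\end{align*}
and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_weak}]
We construct a vector field that conserves the total spin, has a small divergence with respect to $\mu$, and rotates the box $B_L$ at almost unit speed. \\

\textbf{Step 1.} Choice of the compensating regions. \\

For $j\in\Z$ let $\omega^j$ be the translate of $\omega$ by $3Rj$ in the first coordinate direction. These functions have disjoint supports. We write $D_j=D_{\omega^j}$, $Z_j=Z_{\omega^j}$ and $M_j=\sum_p\omega_p^j\phi_p$. Then
\begin{align}\label{e_DM}
D_jM_j=\ii M_j,\qquad D_jM_l=0\quad(l\neq j),\qquad\|Z_j\|_2\leq m^{-3}.
\end{align}
The sequence $(M_j)$ is stationary. By the Gibbs property, each $M_j$ is almost surely nonzero.

For $l\in\{1,\dots,m\}$ let
\begin{align*}
T^{(l)}=\sum_{1\leq j\leq m,\ j\neq l}\frac{|M_j|^2}{|M_l|^2+|M_j|^2}.
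\end{align*}
If $|M_l|$ is the $(r+1)$-th largest of $|M_1|,\dots,|M_m|$, then $T^{(l)}\geq r/2$. Hence we have the pointwise bound $\sum_l1/\max\{1,T^{(l)}\}\lesssim\log m$. It follows that for some deterministic $l$, the expectation of the $l$-th term is at most of order
\begin{align*}
\epsilon:=\frac{\log m}{m}.
\end{align*}
By stationarity we may shift this index to $0$. Let $\mathcal J=\{1-l,\dots,m-l\}\setminus\{0\}$ be the set of the remaining indices.

We apply Lemma~\ref{l_balance} with
\begin{align*}
w=M_0,\qquad u_j=\frac{M_j}{s_j},\qquad s_j=\big(|M_0|^2+|M_j|^2\big)^{\frac12}\qquad(j\in\mathcal J).
\end{align*}
Then $|u_j|\leq1$ and $|w|\leq s_j$, and the choice of $l$ means that
\begin{align}\label{e_Tstar}
\E[1/T_*]\lesssim\epsilon .
\end{align}
Define the vector field
\begin{align*}
b=\sum_{j\in\mathcal J\cup\{0\}}c_jD_j,\qquad c_0=\rho,\qquad c_j=-\frac{a_j}{s_j}\quad(j\in\mathcal J).
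\end{align*}
By~\eqref{e_balance} we have $|c_j|\leq4$ and
\begin{align}\label{e_conserve}
\sum_{j\in\mathcal J\cup\{0\}}c_jM_j=0 .
\end{align}
Thus $b$ conserves the total spin exactly. \\

\textbf{Step 2.} The speed $\rho$ is close to one. \\

Suppose that functions $v_j$, $j\in\mathcal J$, satisfy
\begin{align*}
|v_j|\leq\frac{|u_j|}{T_*},\qquad D_jv_j=\ii\sigma v_j,\qquad D_jv_l=0\quad(l\neq j)
\end{align*}
with $\sigma\in\{1,2\}$. For $j\neq l$, Lemma~\ref{l_ward} gives $\ii\sigma\E[v_j\overline{v_l}]=\E[v_j\overline{v_l}Z_j]$, and therefore $|\E[v_j\overline{v_l}]|\leq m^{-3}$. Moreover $\sum_j|v_j|^2\leq1/T_*$. Together with~\eqref{e_Tstar}, this shows
\begin{align}\label{e_phases}
\E\Big|\sum_{j\in\mathcal J}v_j\Big|^2\leq\E[1/T_*]+\frac1m\lesssim\epsilon .
\end{align}
The functions $s_j$ and $T_*$ depend only on the moduli $|M_l|$, so they are constant along all the flows. By~\eqref{e_DM}, the estimate~\eqref{e_phases} therefore applies to $v_j=u_j^2/T_*$ and to $v_j=|w|u_j/(s_jT_*)$. Since $1-\rho\leq1/T_*+|W/T_*|^2$, the first choice yields
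\begin{align}\label{e_rho}
\|1-\rho\|_2^2\leq\E[1-\rho]\lesssim\epsilon .
\end{align}

\medskip

\textbf{Step 3.} The divergence of $b$ is small. \\

The coefficient $\rho$ depends on $M_0$ only through $|M_0|$, so that $D_0\rho=0$. Let $U$ be bounded and absolutely continuous along the flows, with integrable derivatives. Applying Lemma~\ref{l_ward} to each $c_jU$ gives
\begin{align}\label{e_ibp}
\E[bU]=\E[U\zeta],\qquad\text{where}\quad\zeta=\sum_{j\in\mathcal J\cup\{0\}}c_jZ_j-\sum_{j\in\mathcal J}D_jc_j .
\end{align}
The first sum has $L^2$ norm at most $4m^{-2}$. For the second sum,~\eqref{e_balance} and~\eqref{e_balance_der} give
\begin{align*}
\Big|\sum_{j\in\mathcal J}D_jc_j\Big|\leq2|\lambda|\,\Big|\sum_{j\in\mathcal J}\frac{u_j}{s_j}\Big|+\sum_{j\in\mathcal J}\frac{4|u_j|^3}{T_*^2}\leq4\,\Big|\sum_{j\in\mathcal J}\frac{|w|u_j}{s_jT_*}\Big|+\frac4{T_*}.
\end{align*}
By~\eqref{e_phases},~\eqref{e_Tstar} and $T_*\geq1$, we conclude that
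\begin{align}\label{e_zeta}
\|\zeta\|_2^2\lesssim\epsilon .
\end{align}

\medskip

\textbf{Step 4.} The length of $b$. \\

Let $F\in\cC$, and let $\gamma$ be as in~\eqref{e_D}. All the functions $\omega^j$ that occur in $b$ are supported in $B_{3mR}$. Let $\langle\gamma\rangle$ be the average of $\gamma$ over $B_{6mR}$, and set $h=\vartheta_{3mR}\,(\gamma-\langle\gamma\rangle)$. The discrete Poincar\'e inequality on $B_{6mR}$ gives
\begin{align*}
|\nabla h|^2+R^{-2}\sum_p|h_p|^2\lesssim m^2|\nabla\gamma|^2\leq m^2\,\Gamma(F).
\end{align*}
By~\eqref{e_conserve}, the constant $\langle\gamma\rangle$ does not contribute to $bF$. Hence
\begin{align*}
bF=\sum_jc_j\sum_p\omega^j_p\re\big(\ii\phi_p\overline{h_p}\big).
\end{align*}
Let $\mathcal K$ be the convolution kernel of $(R^{-2}-\Delta)^{-1}$ on $\Z^d$. The Cauchy--Schwarz inequality yields
\begin{align*}
|bF|\lesssim m\,\Gamma(F)^{\frac12}\sum_jQ_j^{\frac12},\qquad\text{where}\quad Q_j=\sum_{p,q}\omega_p^j\omega_q^j\,\mathcal K(p-q)\re(\phi_p\overline{\phi_q}).
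\end{align*}
From the Fourier representation, $|\mathcal K(p)|\leq\mathcal K(0)$, with $\mathcal K(0)\lesssim R$ if $d=1$ and $\mathcal K(0)\lesssim\log R$ if $d=2$. Thus $\E Q_j\lesssim R^d\mathcal K(0)\chi_{2R}\lesssim R^2\chi_{2R}(\log R)^{d-1}$, and
\begin{align}\label{e_length}
\E|bF|\lesssim m^2\Big(R^2\chi_{2R}(\log R)^{d-1}\Big)^{\frac12}\cE(F)^{\frac12}.
\end{align}

\medskip

\textbf{Step 5.} Conclusion. \\

Let $\tilde A=\frac1{2\pi}\int_0^{2\pi}\theta\,A\circ\mathcal R_\theta\,d\theta$. This is a function of the spins in $B_L$, and $|\tilde A|\leq\pi$. Because $A$ is charged, $\theta\mapsto\tilde A\circ\mathcal R_\theta$ is Lipschitz with derivative $A\circ\mathcal R_\theta$. On $B_L$ we have $\omega^0=1$ and $\omega^j=0$ for $j\neq0$. Hence $b\tilde A=\rho A$. An application of~\eqref{e_ibp} to $U=F\tilde A$ gives
\begin{align*}
\E[FA]=\E[F(1-\rho)A]+\E[F\tilde A\,\zeta]-\E[\tilde A\;bF].
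\end{align*}
The three terms are estimated by~\eqref{e_rho},~\eqref{e_zeta} and~\eqref{e_length}, respectively.
\end{proof}

\section{Transport of spin: proof of Theorem~\ref{t_transport}}\label{s_transport}

\begin{proof}[Proof of Theorem~\ref{t_transport}]
Let $\gamma$ be the complex gradient of $U$ as in~\eqref{e_D}, and fix $e\in\mathbb C$ with $|e|=1$. It suffices to estimate $\E\re(e\,\overline{(\gamma_p-\gamma_q)})$. We create the spin $e$ near $p$ and remove it near $q$, in both cases by rotating $m$ blocks. \\

\textbf{Step 1.} A law of large numbers. \\

For $j=1,\dots,m$ let $\omega^j$ be the translate of $\vartheta_\ell$ centered at $p+2\ell-4\ell j$. These functions have disjoint supports in the interval $I=(p-4m\ell,p)$. Define $D_j$, $Z_j$ and $M_j$ as in Section~\ref{s_restoration}. Lemma~\ref{l_twist} with $K=1$ gives $\|Z_j\|_2\lesssim1$. Let
\begin{align*}
v=\E|M_j|^2,\qquad C_{jl}=\sum_{r,s}\omega_r^j\omega_s^l\,G(r-s).
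\end{align*}
By Proposition~\ref{p_static} (i) and (iii), and by the Cauchy--Schwarz inequality,
\begin{align*}
v\sim\ell^{1+\alpha},\qquad0\leq C_{jl}\leq C_{jj}=\frac v2,\qquad\sum_{j,l}C_{jl}\leq V_{4m\ell}\lesssim(m\ell)^{1+\alpha}.
\end{align*}
We apply Lemma~\ref{l_balance} with $u_j=M_j/\sqrt{mv}$ and $w=-\ii e$. Then $\E T=1$. Proposition~\ref{p_static} (ii) gives $\cov(|M_j|^2,|M_l|^2)\leq4C_{jl}^2$ and $\E[M_j^2\overline{M_l}^{\,2}]\leq8C_{jl}^2$. Therefore
\begin{align*}
\var(T)+\E|W|^2\lesssim\frac{1}{(mv)^2}\sum_{j,l}C_{jl}^2\lesssim m^{\alpha-1}.
\end{align*}
Since $1-\rho\leq2|1-T|+|W|$, we obtain
\begin{align}\label{e_rho2}
\|1-\rho\|_2\lesssim m^{-\frac{1-\alpha}2}.
\end{align}

\medskip

\textbf{Step 2.} Creating spin near $p$. \\

Let $b_p=(mv)^{-1/2}\sum_ja_jD_j$. By Lemma~\ref{l_balance} and $|u_j|^2\leq T_*$,
\begin{align}\label{e_aj}
\sum_ja_j\,\ii u_j=\rho e,\qquad\sum_ja_j^2\leq16,\qquad|D_ja_j|\leq8 .
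\end{align}
In~\eqref{e_D} we substitute $\gamma_r=\gamma_p+\sum_{r\leq s<p}(\gamma_s-\gamma_{s+1})$ for $r\in I$. With the partial sums $S^j_s=\sum_{r\leq s}\omega_r^j\phi_r$, this gives
\begin{align*}
b_pU=\rho\re(e\,\overline{\gamma_p})+E_p,\qquad E_p=\frac1{\sqrt{mv}}\sum_ja_j\sum_{s\in I}\re\Big(\ii S_s^j\,\overline{(\gamma_s-\gamma_{s+1})}\Big).
\end{align*}
Because $G\geq0$, we have $\E|S_s^j|^2\leq v$. Hence~\eqref{e_aj} and the Cauchy--Schwarz inequality yield
\begin{align}\label{e_Ep}
\E|E_p|\leq\frac4{\sqrt{mv}}\Big(\sum_j\sum_{s\in I}\E|S_s^j|^2\Big)^{\frac12}\cE(U)^{\frac12}\lesssim(m\ell)^{\frac12}\,\cE(U)^{\frac12}.
\end{align}

\medskip

\textbf{Step 3.} Conclusion. \\

The mirror image of this construction in the interval $(q,q+4m\ell)$ produces $b_q$, $\rho'$ and $E_q$ with the same properties. The vector field $b=\rho'b_p-\rho\,b_q$ satisfies
\begin{align*}
bU=\rho\rho'\re\big(e\,\overline{(\gamma_p-\gamma_q)}\big)+\rho'E_p-\rho E_q .
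\end{align*}
The two intervals are disjoint. So $\rho'$ is constant along the flows that occur in $b_p$, and $\rho$ is constant along those that occur in $b_q$. Lemma~\ref{l_ward} and~\eqref{e_aj} give
\begin{align*}
\big|\E[\rho'\,b_pU]\big|=\frac1{\sqrt{mv}}\Big|\sum_j\E\big[U\rho'(a_jZ_j-D_ja_j)\big]\Big|\lesssim m^{\frac12}\ell^{-\frac{1+\alpha}2}\|U\|_2 ,
\end{align*}
and the same bound holds for $\E[\rho\,b_qU]$. Finally, by~\eqref{e_rho2} and $|\gamma_p-\gamma_q|^2\leq|p-q|\,\Gamma(U)$,
\begin{align*}
\E\big[(1-\rho\rho')|\gamma_p-\gamma_q|\big]\lesssim m^{-\frac{1-\alpha}2}|p-q|^{\frac12}\cE(U)^{\frac12}.
\end{align*}
The last three displays and~\eqref{e_Ep} prove the theorem.
\end{proof}

\section{Dynamic scaling: proofs of the main results}\label{s_proofs}

\subsection{Proof of Theorem~\ref{t_chain} and Theorem~\ref{t_plane}}

We first transfer Theorem~\ref{t_restoration} to linear observables.

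\begin{lemma}\label{l_linear}
Consider the chain with $\beta\leq\beta_c$, or the planar model. Let $f\in C_c^\infty(\R^d)$, not necessarily nonnegative, and let $X=\sum_pf(p/L)x_p^1$. For every $\delta>0$ there is a constant $C$ such that for all $L\geq2$,
\begin{align*}
\|P_tX\|_2^2\leq\delta\,L^d\chi_L\qquad\text{for all }t\geq C\,L^2\chi_L(\log L)^{d-1}.
\end{align*}
The same holds with $x^2_p$ in place of $x^1_p$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_linear}]
Let $\sigma^2=L^d\chi_L$. Proposition~\ref{p_static} (i) and (ii) give $\E X^4\lesssim\sigma^4$. For $a>0$ let $A=X\,\mathbf 1_{\{|X|\leq a\sigma\}}$. Then $\|X-A\|_2\lesssim\sigma/a$. We fix $a$ so that this norm is at most $\frac12\sqrt\delta\,\sigma$.

The function $A$ is charged, because $A\circ\mathcal R_\pi=-A$. It depends only on the spins in a box whose size is a fixed multiple of $L$. We apply Theorem~\ref{t_restoration} with $\sqrt\delta/(2a)$ in place of $\delta$, and use $\chi_{CL}\leq(4C)^d\chi_L$. This gives $\|P_tA\|_2\leq\frac12\sqrt\delta\,\sigma$ in the stated range of $t$.
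\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_chain} and Theorem~\ref{t_plane}]
The function $f$ is nonnegative, and it is bounded below by a positive constant on some cube. So Proposition~\ref{p_static} (i) gives $\E X_L^2\sim L^d\chi_L$ for $L\geq L_0$. Moreover $\cE(X_L)\lesssim L^{d-2}$. Jensen's inequality for the spectral measure of $X_L$ yields
\begin{align*}
\frac{\E[X_LP_tX_L]}{\E X_L^2}\geq\exp\Big(-t\,\frac{\cE(X_L)}{\E X_L^2}\Big)\geq\exp\Big(-\frac{Ct}{L^2\chi_L}\Big).
\end{align*}
Hence $\tau_L(\delta)\gtrsim\log(1/\delta)\,L^2\chi_L$. On the other hand $\E[X_LP_tX_L]=\|P_{t/2}X_L\|_2^2$, so Lemma~\ref{l_linear} gives $\tau_L(\delta)\leq C(\delta)L^2\chi_L(\log L)^{d-1}$. This proves Theorem~\ref{t_plane}. For Theorem~\ref{t_chain} it remains to insert Proposition~\ref{p_static} (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{t_limit}}

We write $\Gamma_L=L^{2+\alpha}\Gamma$, $\cE_L=L^{2+\alpha}\cE$ and $P^L_t=P_{L^{2+\alpha}t}$. Let
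\begin{align*}
Y_a=L^{-\frac{1+\alpha}2}\sum_pf_a(p/L)\cdot x_p,\qquad\Psi=h(Y_1,\dots,Y_k),
\end{align*}
regarded as functions of the configuration. The quantities $\Gamma_L(Y_a,Y_{a'})$ are deterministic, and
\begin{align}\label{e_gamma_limit}
\lim_{L\to\infty}\Gamma_L(Y_a,Y_{a'})=\int_\R f_a'\cdot f_{a'}'\,d\theta .
\end{align}

\begin{lemma}\label{l_bg}
For all integers $m\geq1$ and $L\geq m^2$, and all $U$ in the domain of $\cE$,
\begin{align*}
|\cE_L(\Psi,U)|\lesssim m^{-\frac{1-\alpha}2}\,\cE_L(U)^{\frac12}+m^{\frac52}\|U\|_2 .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_bg}]
It suffices to consider $U\in\cC$. We start with $\Psi=Y_a$. Let $\xi=-\Delta\big(f_a(\cdot/L)\big)$. Then $\sum_p\xi_p=0$ and $\sum_p|\xi_p|\lesssim1/L$, and $\xi$ is supported in $\{|p|\lesssim L\}$. A summation by parts gives
\begin{align*}
\cE_L(Y_a,U)=L^{\frac{3+\alpha}2}\sum_p\xi_p\cdot\E[\partial_pU-\partial_0U].
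\end{align*}
Theorem~\ref{t_transport} therefore implies
\begin{align*}
|\cE_L(Y_a,U)|\lesssim\Big(\Big(\frac{m\ell}L\Big)^{\frac12}+m^{-\frac{1-\alpha}2}\Big)\cE_L(U)^{\frac12}+m^{\frac12}\Big(\frac L\ell\Big)^{\frac{1+\alpha}2}\|U\|_2 .
\end{align*}
The choice $\ell=\lfloor L/m^2\rfloor$ proves the claim for $Y_a$.

For general $\Psi$ let $h_a=\partial_ah(Y_1,\dots,Y_k)$. The chain rule and the product rule give
\begin{align*}
\cE_L(\Psi,U)=\sum_a\Big(\cE_L(Y_a,h_aU)-\E\big[U\,\Gamma_L(Y_a,h_a)\big]\Big).
\end{align*}
By~\eqref{e_gamma_limit}, the functions $h_a$, $\Gamma_L(h_a)$ and $\Gamma_L(Y_a,h_a)$ are bounded uniformly in $L$. In particular $\cE_L(h_aU)\lesssim\cE_L(U)+\|U\|_2^2$. The claim now follows from the linear case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_limit}]
By Proposition~\ref{p_static}, $\E|Y_0^L|^4\lesssim1$. We use the forward-backward martingale decomposition~\cite{LZ88}. It writes an increment of a component of $Y^L$ over $[s,t]$ as half the difference of two continuous martingale increments, one for each direction of time. Both have the deterministic quadratic variation $2(t-s)\Gamma_L(Y_a)$. Hence $\E|Y_t^L-Y_s^L|^4\lesssim|t-s|^2$, and tightness follows from Kolmogorov's criterion.

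Stationarity and reversibility pass to the limit. So do second moments, by the bound on the fourth moments. At $\beta_c$ we have $\chi_L\sim L^\alpha$. Thus Lemma~\ref{l_linear} shows that $\sup_{L\geq2}\|P_t^LY_a\|_2\to0$ as $t\to\infty$. This proves (i).

Let us turn to (ii). For $0\leq s\leq t\leq1$ let $U_s=\Psi-P_s^L\Psi$. The spectral theorem gives
\begin{align*}
\cE_L(U_s)\leq\cE_L(\Psi)\lesssim1,\qquad\|U_s\|_2^2\leq s\,\cE_L(\Psi)\lesssim t,
\end{align*}
and
\begin{align*}
\cE_L(\Psi)-\frac1{2t}\,\E\big(h(Y_t^L)-h(Y_0^L)\big)^2=\frac1t\int_0^t\cE_L(\Psi,U_s)\,ds .
\end{align*}
We apply Lemma~\ref{l_bg} with $m=\lceil t^{-1/6}\rceil$. For $L\geq m^2$, the absolute value of the right-hand side is at most of order
\begin{align*}
m^{-\frac{1-\alpha}2}+m^{\frac52}t^{\frac12}\lesssim t^{\frac{1-\alpha}{12}}.
\end{align*}
By~\eqref{e_gamma_limit}, $\cE_L(\Psi)$ converges along the chosen subsequence to the main term of~\eqref{e_mobility}. Letting $L\to\infty$ at fixed $t$ proves (ii).
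\end{proof}

\subsection{Proof of Theorem~\ref{t_torus}}

\begin{proof}[Proof of Theorem~\ref{t_torus}]
We extend $\Gamma$ and $\cE$ to complex functions by adding the contributions of the real and imaginary parts. By the spectral theorem,
\begin{align}\label{e_variational}
\int_0^\infty\E\big[\overline{\hat\phi_k}\,P_t\hat\phi_k\big]\,dt=\sup_F\frac{|\E[F\hat\phi_k]|^2}{\cE(F)},
\end{align}
where $F$ ranges over the domain of $\cE$ or over a core. Since $\cE(\overline{\hat\phi_k})=2\Lambda(k)$, the choice $F=\overline{\hat\phi_k}$ gives the lower bound in~\eqref{e_torus}.

For the upper bound let $D=D_\omega$ with $\omega\equiv1$. The global rotation preserves the canonical ensemble with total spin zero, and $D\hat\phi_k=\ii\hat\phi_k$. Hence $|\E[F\hat\phi_k]|=|\E[\hat\phi_k\,DF]|$. Because $\hat\phi_0=0$, formula~\eqref{e_D} and Parseval's identity give
\begin{align*}
|DF|^2\leq Q\,\Gamma(F),\qquad\text{where}\quad Q=\sum_{k'\neq0}\frac{|\hat\phi_{k'}|^2}{\Lambda(k')}.
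\end{align*}
So the supremum in~\eqref{e_variational} is at most $\E[|\hat\phi_k|^2Q]$. This is the upper bound in~\eqref{e_torus}.

Now let $d=3$ and assume~\eqref{e_hypothesis}. For $k=k_*$, the left-hand side of~\eqref{e_torus} is at least $N^{4-\eta-o(1)}$. By the Cauchy--Schwarz inequality, the right-hand side is at most
\begin{align*}
N^{o(1)}\sum_{k'\neq0}|k'|^{-4+\eta}\leq N^{4-\eta+o(1)}\sum_{p\in\Z^3,\ 0<|p|\leq N}|p|^{-4+\eta}.
\end{align*}
The last sum is $O(\log N)$, because $\eta\leq1$.
\end{proof}

\appendix

\section{Basic properties of the two-component ferromagnet}\label{a_static}

For a finite set $S$, let $G_S(p,q)$ be the expectation of $x_p^1x_q^1$ in the system on $S$ with free boundary conditions. We use the following known facts about the two-component $|\varphi|^4$ model with nonnegative couplings. A general reference is~\cite{FFS92}.

\begin{itemize}
\item \emph{Ginibre's inequality}~\cite{Gin70}. Expectations of monomials in the $\phi_p$ and $\overline{\phi_p}$ are nonnegative and nondecreasing in each coupling. They are bounded uniformly in the volume by superstability~\cite{LP76}, also for periodic boundary conditions. Hence the free measures converge to a translation-invariant and $O(2)$-invariant Gibbs measure $\mu$, and $G_S(p,q)\uparrow G(p-q)$. In particular, $G$ is nondecreasing and left-continuous in $\beta$.

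\item \emph{The Gaussian inequality}~\cite{Bri77,BFS82}. The function $F(pq|rs)=\E[x_p^1x_q^1x_r^2x_s^2]$ satisfies $0\leq F(pq|rs)\leq G(p-q)G(r-s)$.

\item \emph{The Simon--Lieb--Rivasseau inequality}~\cite{Sim80,Lie80,Riv80,BFS82}. For $p\in S\subset S'$ and $r\in S'\setminus S$,
\begin{align}\label{e_SL}
G_{S'}(p,r)\leq\sum_{s\in S,\ q\in S'\setminus S}G_S(p,s)\,J(s-q)\,G_{S'}(q,r).
\end{align}
It holds for arbitrary nonnegative couplings, and in particular on a torus.

\item \emph{The infrared bound}~\cite{FILS78}. Consider the chain on $\Z/N\Z$, with $N$ even and with the periodized interaction. Its two-point function $G^N$ satisfies
\begin{align}\label{e_IR}
\sum_pG^N(p)\,e^{-\ii kp}\lesssim\frac1{\beta|k|^\alpha}\qquad\text{for }k\in\tfrac{2\pi}N\Z,\quad0<|k|\leq\pi .
\end{align}
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{p_static}]
Since $G\geq0$, counting pairs of sites gives $V_L\leq L^d\chi_L\leq V_{2L}$. The triangle inequality gives $V_{aL}\leq a^{2d}V_L$. These two facts imply (i).

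By $O(2)$-invariance, the tensor of fourth moments is a combination of the three pairings. Therefore $\E[\phi_p\phi_q\overline{\phi_r}\,\overline{\phi_s}]=4F(pr|qs)+4F(ps|qr)$, and (ii) follows from the Gaussian inequality.

For (iii) we use the finite-size criterion of~\cite{Sim80,Lie80} in the form of~\cite{DT16}, averaged over the radius as in~\cite{BB24}. Let
\begin{align*}
\varphi_\beta(\ell)=\sum_{|s|\leq\ell<|q|}G_{B_\ell}(0,s)\,J(s-q).
\end{align*}
This is a continuous function of $\beta$. We apply~\eqref{e_SL} with $S=(p+B_\ell)\cap S'$, sum over $r$, maximize over $p$ and let $S'\uparrow\Z$. This shows that
\begin{align}\label{e_criterion}
\chi\leq\frac{\chi_\ell}{1-\varphi_\beta(\ell)}\qquad\text{whenever }\varphi_\beta(\ell)<1 .
\end{align}
The choice $\ell=0$ gives $\beta_c>0$. Since $\alpha<1$, we also have
\begin{align}\label{e_average}
\min_{0\leq\ell\leq L}\varphi_\beta(\ell)\lesssim\frac\beta L\sum_{\ell=0}^L\sum_{|s|\leq\ell}G(s)\,(\ell+1-|s|)^{-\alpha}\lesssim\beta\chi_LL^{-\alpha}.
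\end{align}

Let $0<\beta<\beta_c$. By~\eqref{e_average} there is an $\ell$ with $\varphi_\beta(\ell)\leq1/4$. For large $N$, the corresponding quantity on the torus is then at most $1/2$. By~\eqref{e_SL}, $\sum_pG^N(p)\leq2(2\ell+1)G^N(0)$, which is bounded in $N$. So the zero mode does not contribute as $N\to\infty$. Ginibre's inequality and~\eqref{e_IR} yield
\begin{align*}
V_L\lesssim\frac1\beta\int_{-\pi}^\pi\min\{L^2,k^{-2}\}\,|k|^{-\alpha}\,dk\lesssim\frac{L^{1+\alpha}}\beta .
\end{align*}
Since $V_1\geq G_{\{0\}}(0,0)>0$, the case $L=1$ shows that $\beta_c<\infty$. By left-continuity and monotonicity in $\beta$, we get $\chi_L\lesssim L^\alpha$ for all $\beta\leq\beta_c$. Together with $\chi_L\leq\chi$, this is the upper bound in (iii).

For the lower bound,~\eqref{e_average} provides a constant $c>0$ with the following property. If $\beta\leq\beta_c$ and $\chi_L\leq cL^\alpha$, then $\varphi_\beta(\ell)\leq1/2$ for some $\ell\leq L$. In that case~\eqref{e_criterion} gives $\chi\leq2\chi_L$. Hence $\chi_L\geq\min\{cL^\alpha,\chi/2\}$.

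Finally, suppose that $\chi(\beta_c)<\infty$. By~\eqref{e_average}, $\varphi_{\beta_c}(\ell)<1$ for some $\ell$. This remains true slightly above $\beta_c$. Then~\eqref{e_criterion} contradicts the definition of $\beta_c$.
\end{proof}

\end{document}
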